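\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\mm}{m}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title[Maximal homology torsion growth]{Towers of hyperbolic 3-manifolds with maximal homology torsion growth}
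\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every orientable hyperbolic $3$-manifold of finite volume has a cofinal tower of regular finite covers $M_j$ with $\log|\tors H_1(M_j;\Z)|/\vol(M_j)\to 1/(6\pi)$. Thus L\^e's upper bound is attained for every such manifold, as he conjectured.
\end{abstract}

\maketitle

\section{Introduction}

The torsion in the homology of a hyperbolic manifold can be exponentially large in the volume. Liu (\cite{Liu19}) constructed towers with this property over every closed hyperbolic $3$-manifold, without requiring the covers to be regular. Alexandrov (\cite{Ale25}) obtained exponential growth in all degrees $1,\dots,n-2$ along cyclic covers of one arithmetic $n$-manifold for each $n\ge3$, which shows that the bound of Bader--Gelander--Sauer (\cite{BGS20}) is sharp. Neither construction makes the injectivity radius tend to infinity.

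For covers that do converge to $\HH^3$, the conjectures of Bergeron--Venkatesh (\cite{BV13}), L\"uck (\cite{Luc13}) and L\^e (\cite{Le18}) predict the growth rate $1/(6\pi)$. One inequality is known.

\begin{theorem}[\cite{Le18}]\label{theorem: Le}
Let $M$ be an orientable hyperbolic $3$-manifold of finite volume, and let $M_j$ be a tower of regular finite covers of $M$ with $\bigcap_j\pi_1(M_j)=1$. Then
\[\limsup_{j\to\infty}\frac{\log|\tors H_1(M_j;\Z)|}{\vol(M_j)}\le\frac1{6\pi}.\]
\end{theorem}

L\^e conjectured that suitable regular covers attain this bound; see also the questions in \cite{AFW15}. We confirm this. Call a tower \emph{cofinal} if every finite cover of $M$ is covered by one of its members.

\begin{theorem}\label{theorem: main}
Every orientable hyperbolic $3$-manifold $M$ of finite volume has a cofinal tower of finite covers $M_j$, all regular over $M$, such that
\[\lim_{j\to\infty}\frac{\log|\tors H_1(M_j;\Z)|}{\vol(M_j)}=\frac1{6\pi}.\]
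\end{theorem}

Compared with the three-dimensional case of \cite{Ale25}, the base is arbitrary, the tower is cofinal, and the rate is optimal. To our knowledge, no finitely presented group was previously known to have positive first homology torsion growth along a chain of normal subgroups with trivial intersection; see \cite[Section~1]{ABFG25}.

We deduce the theorem from a statement about the logarithmic Mahler measure $\mm(\Delta_K)$ of the multivariable Alexander polynomial of a manifold $\HH^3/K$.

\begin{theorem}\label{theorem: Mahler}
Let $\Gamma<\operatorname{PSL}_2(\mathbb C)$ be a cocompact lattice and $\eps>0$. Every finite-index subgroup of $\Gamma$ contains a torsion-free finite-index subgroup $K$, normal in $\Gamma$, with $b_1(K)\ge2$ and
\[\mm(\Delta_K)\ge\Big(\frac1{6\pi}-\eps\Big)\vol(\HH^3/K).\]
\end{theorem}

Alexandrov's induction on the dimension then extends his growth estimate to every compact commensurability class of simplest type. (For this corollary, \cite{Liu19} would also serve as the base case.)

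\begin{corollary}\label{corollary: higher}
Every closed arithmetic hyperbolic $n$-manifold of simplest type, $n\ge3$, has an infinite tower of finite covers $M_j$ such that $\log|\tors H_i(M_j;\Z)|\ge c\vol(M_j)$ for some $c>0$ and all $i=1,\dots,n-2$.
\end{corollary}

For $n\ge4$ these towers are not cofinal. Also, Theorem~\ref{theorem: main} is an existence statement, and does not decide what happens along every regular tower or along congruence towers. Guo (\cite{Guo26}) has found non-regular towers of cusped manifolds with trivial intersection and no torsion at all.

The proof uses the Markov graph of a pseudo-Anosov monodromy. Subgraphs cut out by cohomology classes of finite covers give lower bounds for $\mm(\Delta_K)$; this idea comes from the work of Liu (\cite{Liu20}) and Hadari (\cite{Had20}) on McMullen's conjecture. We construct a subgraph that keeps almost all of the $L^2$-torsion and in which every cycle meets a sparse set of edges carrying independent variables. Its Mahler measure can be estimated by Gurvits's capacity inequality.

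\subsection*{Structure of the paper}
Section~\ref{section: preliminaries} recalls the facts we need about subgroups, determinants and Markov graphs. Section~\ref{section: proof} derives the results above from two lemmas. The first constructs the subgraph and is proved in Section~\ref{section: freeing}. The second estimates its Mahler measure and is proved in Section~\ref{section: estimate}.

\section{Preliminaries}\label{section: preliminaries}

\subsection{Subgroups of lattices}
Fix a cocompact lattice $\Gamma<\operatorname{PSL}_2(\mathbb C)$, possibly with torsion. It is hyperbolic and cubulable (\cite{BW12}). It is virtually special, and virtually fibred with $b_1\ge2$ (\cite{Ago13}). Let $G$ be a torsion-free subgroup of finite index, and write $\vol(G)=\vol(\HH^3/G)$.

By tameness and the covering theorem (\cite{Ago04,CG06,Can96}), a finitely generated subgroup of $G$ is either quasiconvex or a virtual fibre group. In particular, it is quasiconvex if it has more than one end, or if it lies in the kernel of a non-zero non-fibred class. Products of finitely many cosets of quasiconvex subgroups are closed in the profinite topology of $G$ (\cite{Ago13,Min06}). We also use the following theorem from a recent preprint of Bustamante--Reyes--Riolo.

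\begin{theorem}[{\cite[Theorem~E]{BRR26}}]\label{theorem: BRR}
Let $\mathcal Q$ be a finite collection of quasiconvex subgroups of a hyperbolic cubulable group $\Gamma$. Every finite-index subgroup of $\Gamma$ contains a finite-index normal subgroup $K$ of $\Gamma$ such that $K\cap Q_1Q_2\subset(K\cap Q_1)(K\cap Q_2)$ for all $Q_1,Q_2\in\mathcal Q$.
\end{theorem}

\subsection{Determinants}
An operator $x$ affiliated with a group von Neumann algebra is \emph{log-integrable} if $\|x\|_{\log}=\tr\log(1+|x|)$ is finite. Both $\|x+y\|_{\log}$ and $\|xy\|_{\log}$ are at most $\|x\|_{\log}+\|y\|_{\log}$ (\cite{DSZ16}). For a square matrix $A$ of such operators, let $\ld(A)=\tr\log|A|$, where the trace is summed over the diagonal. This is the logarithm of the Fuglede--Kadison determinant. It is additive on products and on block triangular matrices, is unchanged by induction to a larger group, and is multiplied by the index on restriction to a finite-index subgroup (\cite{HS07,Luc02}).

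Suppose that $G$ is torsion-free, residually finite and free-by-abelian. These properties pass to the free product of $G$ with a free group. The division closure $\DD(G)$ of $\Q G$ in the affiliated operators is then a skew field (\cite{Lin93}). A matrix over $\Z G$ that is invertible over $\DD(G)$ has $\ld\ge0$ (\cite[Chapter~13]{Luc02}). Every element of $\DD(G)$ is an entry of the inverse of a matrix over $\Q G$, and is therefore log-integrable. For an epimorphism $\phi\colon G\to\Z$, the field $\DD(G)$ embeds in the field of skew Laurent series over $\DD(\ker\phi)$ (\cite[Lemma~10.69]{Luc02}).

The next lemma says that a free generator can be specialised at a bounded cost.

\begin{lemma}\label{lemma: substitution}
Let $A,A'$ be square matrices of the same size over $\DD(G)$, where $A'$ has only one non-zero row. Let $\xi\in\DD(G)$, and let $y$ generate the second factor of $G*\Z$. Then
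\[\ld(A+yA')\ge\ld(A+\xi A')-\tfrac12\ld(2+2\xi\xi^*).\]
\end{lemma}

\begin{proof}
We may assume that the other rows of $A$ are independent. Column operations over $\DD(G)$ then reduce the claim to $1\times1$ matrices $a,b$. Writing $a+\xi b$ as a row times a column gives
\[2\ld(a+\xi b)\le\ld(1+\xi\xi^*)+\ld(a^*a+b^*b).\]
It remains to show that $2\ld(a+yb)\ge\ld(a^*a+b^*b)-\log2$. This is clear if $ab=0$. Otherwise $z=-yba^{-1}$ is an injective $R$-diagonal operator, and the Haagerup--Schultz formula (\cite[Section~4]{HS07}) can be written as
\[2\ld(1-z)=\max_{0\le\theta\le1}\ld\big(\theta+(1-\theta)z^*z\big).\]
(Their three cases correspond to the maximum of this concave function being at $0$, at $1$, or at an interior critical point.) Take $\theta=1/2$.
\end{proof}

\subsection{Markov graphs}\label{subsection: graphs}
A \emph{$G$-graph} is a directed graph $X$ with a free cocompact action of $G$ and an invariant sign on each edge. Paths are directed, and a \emph{cycle} is a closed path. Choose representatives $x_1,\dots,x_n$ of the vertex orbits. A path from $gx_i$ to $gsx_j$ has \emph{label} $s$. Its \emph{matrix} has the single entry $\pm s$ in position $(i,j)$, where the sign is the product of the signs of its edges. Let $J$ be the sum of the matrices of the edges of $X/G$. Changing representatives conjugates $J$ by a diagonal matrix of group elements.

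Let $Z_G(X)$ be the determinant of the image of $1-J$ over $\Z[H_1(G)/\tors]$, and put
\[\lambda(X)=\frac{\ld(1-J)}{\vol(G)},\qquad \mu_G(X)=\frac{\mm(Z_G(X))}{\vol(G)}.\]
For an invariant set of edges $E$, put $\dens(E)=|E/G|/\vol(G)$. The numbers $\lambda(X)$ and $\dens(E)$ do not change when $G$ is replaced by a finite-index subgroup $K$, whereas $\mu_K(X)$ depends on $K$.

Suppose that $\psi=(\psi_1,\psi_2)\colon G\to\Z^2$ is onto, has free kernel, and that neither $\psi_i$ is fibred. We call $X$ \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(M1)] There is a $\psi$-equivariant \emph{height} function from the vertices to $\Z^2$ whose increment along each edge is $(0,0)$, $(1,0)$ or $(0,1)$. Paths of constant height have bounded length.
\item[(M2)] There is at most one path from any vertex of $X$ to any other.
\item[(M3)] For every finite set $F$ of vertices, finitely many sets $\langle a\rangle h\langle b\rangle$, with $a,b,h\in G$, cover all $g$ for which paths from $F$ to $gF$ exist but have no common vertex.
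\end{itemize}
Invariant subgraphs of an admissible graph are admissible. If $G'<G$ has finite index, choose $q\ge1$ with $q\Z^2\subset\psi(G')$. Then $X$ is admissible for $G'\cap\psi^{-1}(q\Z^2)$, once we divide $\psi$ and the heights by $q$ and round the heights down. We make this adjustment whenever we need admissibility for a subgroup.

Infinite sums of matrices of paths are taken in the Laurent series field for $\phi=\psi_1+\psi_2$, where they converge by (M1). In particular, $1-J$ is invertible over $\DD(G)$.

There are two ways to decrease $\mu_K$. First, $Z_K(X)$ is a product of non-zero integer Laurent polynomials, one for each strongly connected component of $X/K$. Discarding components therefore does not increase $\mu_K$. Second, let $\alpha\colon G\to\Z$ be a homomorphism. Suppose that the edges have invariant non-negative weights whose sum along any path from a vertex $x$ to $gx$ is $\alpha(g)$. If $X'$ is the subgraph of edges of weight zero, then $Z_K(X')$ is the part of $Z_K(X)$ of lowest $\alpha$-degree. Jensen's formula gives
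\begin{equation}\label{equation: face}
\mu_K(X')\le\mu_K(X)\quad\text{for every finite-index subgroup }K<G.
\end{equation}

\begin{lemma}\label{lemma: Markov}
There are a torsion-free finite-index subgroup $G<\Gamma$ and an admissible $G$-graph $X$ such that $\lambda(X)=1/(6\pi)$ and $\mm(Z_K(X))=\mm(\Delta_K)$ for every finite-index $K<G$.
\end{lemma}

\begin{proof}
Choose $G$ with $b_1(G)\ge2$ so that $\HH^3/G$ is the mapping torus of a pseudo-Anosov map of a surface $S$. Then $G$ acts on $\widetilde S$ and is generated by $\pi_1(S)$ and a lift $f$ of this map. Take a Markov partition coming from an invariant train track (\cite[Section~3]{BH95}, applied to the complement of a periodic orbit). The vertices of $X$ of \emph{level} $j\in\Z$ are the rectangles $f^{-j}R$, where $R\subset\widetilde S$ is a lift of a rectangle of the partition. An edge goes from a rectangle to each rectangle of the next level whose interior it meets. Orient the expanding directions of the rectangles equivariantly. The sign of an edge records whether the two orientations agree.

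The train track is the $1$-skeleton of a cell structure on $S$. The monodromy is homotopic to a cellular map that permutes the $2$-cells, sends vertices to vertices and infinitesimal edges to infinitesimal edges, and acts on the real edges by $J$. Hence the torsion of the mapping torus is the determinant of $1-J$, up to factors $(1\pm g)^{\pm1}$ with $g$ outside $\pi_1(S)$. The same holds for finite covers. These factors have $\ld=0$ and $\mm=0$. The $L^2$-torsion is $-\vol(G)/(6\pi)$ (\cite[Theorem~4.3]{Luc02}), and the Milnor torsion of $\HH^3/K$ is $\Delta_K$ since $b_1(K)\ge2$ (\cite{Tur01}). This gives both formulas.

We check (M2). By the Markov property, the rectangles $R_0,\dots,R_n$ of a path have a common interior point. Open rectangles are convex in the singular flat metric $d$ on $\widetilde S$, so the interiors of $R_0$ and $R_n$ have connected intersection. This intersection misses all sides of rectangles of intermediate levels, and so it determines $R_1,\dots,R_{n-1}$.

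For (M3), put $d_j(p,p')=d(f^jp,f^jp')$. These metrics have the same geodesics. The $d_j$-length of each straight segment is convex in $j$, and hence so is $d_j(p,p')$. Let $g$ be as in (M3). Suppose that the levels of $F$ lie in $[-r,r]$ and that $g$ shifts levels by $n$. Excluding finitely many $g$, we have $n>2r$.

Fix a path $\gamma$ from $F$ to $gF$ and a common interior point $p$ of its rectangles. For each $j\in[r,n-r]$, another such path, with point $p'$, avoids the rectangle of $\gamma$ of level $j$. So the geodesic $[p,p']$ contains a point $q_j$ on a side of that rectangle. By convexity, $d_i(p,q_j)$ is bounded in terms of $F$ for all $i\in[r,n-r]$.

Let $j$ be the first index for which $q_j$ lies on a stable side, or $j=n-r$ if there is none. The sides lie on leaves through finitely many periodic points of $S$. Thus $p$ stays at bounded $d_i$-distance from one lift of such a point for $j\le i\le n-r$. If $j>r$, then $q_{j-1}$ lies on an unstable side, so the same holds with another lift for $r\le i\le j$. These lifts have infinite cyclic stabilisers. Therefore $g\in F'\langle a\rangle\langle b\rangle F'$, where the finite set $F'\subset G$ depends only on $F$, and $a,b\in F'$. Conjugating $a$ and $b$ gives (M3).

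Finally, choose integral classes $\psi_1,\psi_2$ on the boundary of the fibred cone such that the class of $S$ is a positive combination of them. They are not fibred (\cite{Thu86}). Their common kernel has infinite index in $\pi_1(S)$, so it is free. They are non-negative on closed orbits of the suspension flow (\cite{Fri79}), and hence on cycles of $X/G$. Shortest-path potentials therefore give equivariant heights that do not decrease along edges. Subdivide the edges and pass to a subgroup as above to obtain (M1). This preserves (M2), (M3) and the two formulas.
\end{proof}

\section{Proof of Theorem~\ref{theorem: main}}\label{section: proof}

\subsection{Alexander polynomials}
Suppose that a finite-index subgroup of $G$ acts on an oriented tree $T$ with quasiconvex edge stabilisers. Let $\pi\colon X\to T$ be an equivariant map that sends each edge either to a vertex or, preserving orientation, to an edge. An edge $e$ of $X$ is \emph{free} if, for some such $\pi$, the image $\pi(e)$ is an edge and no other edge in the connected component of $e$ has this image. A free edge remains free in any invariant subgraph containing it.

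\begin{lemma}\label{lemma: freeing}
Let $X$ be an admissible $G$-graph, $i\in\{1,2\}$ and $\eps>0$. There are a finite-index subgroup $G'<G$, a $G'$-invariant subgraph $X'\subset X$ and a $G'$-invariant set $E$ of free edges of $X'$ such that:
\begin{itemize}
\item[(a)] $\mu_K(X')\le\mu_K(X)$ for every finite-index $K<G'$;
\item[(b)] $\dens(E)\le\eps$, and every cycle of $X'/G'$ on which $\psi_i$ is positive meets $E$;
\item[(c)] $\lambda(X')\ge\lambda(X)-\eps$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lemma: estimate}
Let $X$ be an admissible $G$-graph, and let $E$ be an invariant set of free edges that meets every cycle of $X/G$. Every finite-index subgroup of $G$ contains a finite-index subgroup $K$, normal in $\Gamma$, with
\[\mu_K(X)\ge\lambda(X)-2\dens(E).\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{theorem: Mahler}]
Start with the graph $X$ of Lemma~\ref{lemma: Markov}, and apply Lemma~\ref{lemma: freeing} with $i=1$ and then with $i=2$. We obtain a subgraph $X''$ with $\lambda(X'')\ge1/(6\pi)-2\eps$. On each cycle $\psi_1$ or $\psi_2$ is positive, so all cycles meet a set of free edges of density at most $2\eps$. Inside any given finite-index subgroup, Lemma~\ref{lemma: estimate} provides $K$ with
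\[\frac{\mm(\Delta_K)}{\vol(K)}=\mu_K(X)\ge\mu_K(X'')\ge\frac1{6\pi}-6\eps.\qedhere\]
\end{proof}

\subsection{From Mahler measure to torsion}
Mahler measure governs torsion in abelian covers (\cite{Le14,Rai12,Dim16}). We need a version for characteristic covers with a link removed, so we give a proof.

\begin{lemma}\label{lemma: abelian}
Let $N$ be a closed orientable $3$-manifold with $b=b_1(N)\ge2$ and Alexander polynomial $\Delta\ne0$. Let $L\subset N$ be a possibly empty link whose components are non-zero in $H_1(N;\Q)$. For a prime $p$, let $N_p$ be the cover with group $(H_1(N)/\tors)\otimes\Z/p$, and let $L_p$ be the preimage of $L$. Then
\[\limsup_{p\to\infty}p^{-b}\log|\tors H_1(N_p\setminus L_p;\Z)|\ge\mm(\Delta).\]
\end{lemma}

\begin{proof}
Put $\mathcal O=\Z[1/p,\zeta]$, where $\zeta=e^{2\pi i/p}$. The group $H_1(N_p\setminus L_p;\Z[1/p])$ is a direct sum with a summand $H_1(N\setminus L;\mathcal O_\chi)$ for each Galois orbit of non-trivial characters $\chi$ of the deck group. Call such a character \emph{good} if $\Delta(\chi)\ne0$ and $\chi$ is non-trivial on each component of $L$.

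Since $1-\zeta$ is a unit, the summand of a good character equals $H_1(N;\mathcal O_\chi)$. The Alexander ideal of $N$ is $\Delta$ times a power of the augmentation ideal (\cite[Theorem~5.1]{McM02}). So this summand has Fitting ideal $(\Delta(\chi))$, and its order is the prime-to-$p$ part of the norm of $\Delta(\chi)$.

Let $\Delta$ have $r$ terms. For large $p$, the number $\Delta(\chi)$ is the value at $\zeta$ of a polynomial of degree less than $p$ that has at most $r$ terms and is non-zero modulo $p$. By the Vandermonde determinant, its reduction vanishes at $1$ to order less than $r$. Thus the $p$-part of the norm is at most $p^r$, and
\[\log|\tors H_1(N_p\setminus L_p;\Z)|\ge\sum_{\chi\text{ good}}\log|\Delta(\chi)|-O(p^{b-1}\log p).\]

Habegger (\cite[Section~1]{Hab18}) proved that, for fixed non-zero $a_0,\dots,a_n$, there are a constant $A$ and infinitely many primes $p$ for which every non-zero sum $a_0+\sum a_j\zeta_j$ with $\zeta_j^p=1$ has modulus at least $p^{-A}$. Apply this to the coefficients of $\Delta$ and restrict to these primes.

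The set $\{|\Delta|\le s\}$ in the character torus has measure $O(s^\theta)$ for some $\theta\in(0,1]$. As $\Delta$ is Lipschitz, this set contains a proportion $O(s^\theta+p^{-\theta})$ of our characters. In particular, the proportion of good characters tends to $1$. Integrating this bound against $ds/s$ over $[p^{-A},\delta]$ shows that replacing $|\Delta|$ by $\max(|\Delta|,\delta)$ changes the sum above by $p^b\,O(\delta^\theta+p^{-\theta}\log p)$. The function $\log\max(|\Delta|,\delta)$ is continuous, and its integral is at least $\mm(\Delta)$. Let $p\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: main}]
Let $\eps>0$, and let $\Lambda$ be a finite-index normal subgroup of $\pi_1(M)$. It suffices to find a regular finite cover $M'$ with $\pi_1(M')\subset\Lambda$ and $\log|\tors H_1(M';\Z)|\ge(1/(6\pi)-\eps)\vol(M')$. We can then build a cofinal tower recursively, with $\eps\to0$, and apply Theorem~\ref{theorem: Le}.

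If $M$ is closed, apply Theorem~\ref{theorem: Mahler} to $\Gamma=\pi_1(M)$, and then Lemma~\ref{lemma: abelian} to $N=\HH^3/K$. The group $\pi_1(N_p)$ is characteristic in $K$, so it is normal in $\Gamma$.

If $M$ has cusps, choose a slope $s_i$ on each cusp and a large $q$ with all $s_i^q\in\Lambda$. By hyperbolic Dehn filling (\cite{Thu80}), $\Gamma=\pi_1(M)/\langle\!\langle s_i^q\rangle\!\rangle$ is a cocompact lattice with covolume arbitrarily close to $\vol(M)$, and the cores of the filling are closed geodesics. Since $\Gamma$ is virtually special, a power of each core is non-zero in the rational homology of some finite-index subgroup. Use Theorem~\ref{theorem: Mahler} to choose $K$ inside these subgroups and the image of $\Lambda$.

Let $L\subset N=\HH^3/K$ be the preimage of the cores. By normality, all its components are non-zero in $H_1(N;\Q)$. Each $N_p\setminus L_p$ is a regular cover of $M$ of degree $p^b[\Gamma:K]$ whose group lies in $\Lambda$. Lemma~\ref{lemma: abelian} completes the proof.
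\end{proof}

\subsection{Higher dimensions}
\begin{proof}[Proof of Corollary~\ref{corollary: higher}]
We follow \cite{Ale25}. The case $n=3$ follows from Theorem~\ref{theorem: main}. For $n\ge4$, the manifold contains an immersed closed totally geodesic hypersurface of simplest type. By \cite{BHW11}, the group of some orientable finite cover retracts onto the group of a finite cover $\Sigma$ of this hypersurface. Pull back the tower over $\Sigma$ given by induction. The degrees are preserved and the homology groups inject, which handles $i\le n-3$. Poincar\'e duality gives $\tors H_{n-2}\cong\tors H_1$.
\end{proof}

\section{Proof of Lemma~\ref{lemma: freeing}}\label{section: freeing}

We treat $i=1$. The graph $X'/G'$ will be a long piece of the cyclic cover defined by $\psi_1$, with its two ends joined by a fixed finite collection of handles.

Delete the edges of $X/G$ that lie on no cycle, and then the components that are single vertices or simple cycles. This changes neither $\lambda$ nor $\mu_K$. So we may assume that every component of $X/G$ is strongly connected and has a vertex with two outgoing edges. Choose the representatives $x_1,\dots,x_n$ at height zero.

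\subsection{Trees and weights}
Fix $t\in G$ with $\psi_1(t)=1$. By \cite{BS78}, $G$ is an HNN extension with stable letter $t$, a finitely generated base $B\subset\ker\psi_1$, and finitely generated associated subgroups. The base may be chosen to contain any given finite subset of $\ker\psi_1$, so we arrange that every edge label lies in $B\cup Bt$. The base and the associated subgroups are quasiconvex, since $\psi_1$ is not fibred.

Let $T$ be the Bass--Serre tree and $o$ the vertex fixed by $B$. Give $go$ the height $\psi_1(g)$, and orient the edges upwards. The map $\pi(gx_j)=go$ sends paths to directed geodesics. Put $X_y=\pi^{-1}(y)$. For a directed segment $\sigma=[y,z]$, a \emph{$\sigma$-path} is a path from $X_y$ to $X_z$. The same construction for $\psi_2$ gives a tree $T'$ with base vertex $o'$.

Place $gx_j$ at the point $g$ of a Cayley graph. By (M1), paths are uniform quasigeodesics. The sets $X_y$ are uniformly quasiconvex. If $\sigma=[y,z]$ is long, then $X_y$ and $X_z$ are far apart, so the projection of one to the other is uniformly bounded. Hence there are $\kappa\ge1$ and a finite set $F$ of vertices with the following property.
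\begin{itemize}
\item[(T)] A directed segment $\sigma$ of length at least $\kappa$ has trivial stabiliser, and some translate of $F$ meets every $\sigma$-path.
\end{itemize}
We choose $\kappa$ so that this holds in $T'$ too. From now on, a \emph{segment} is a directed segment of length at least $\kappa$.

For a right $G$-set $\Omega$, a \emph{cocycle} is a map $\beta\colon\Omega\times G\to\Z$ with $\beta(\omega,gh)=\beta(\omega,g)+\beta(\omega g,h)$. Given $\omega_0\in\Omega$, it assigns the weight $\beta(\omega_0g,s)$ to an edge from $gx_i$ to $gsx_j$.

\begin{lemma}\label{lemma: face}
Let $H<G$ be quasiconvex. There are a finite transitive $G$-set $\Omega$, a point $\omega_0$ fixed by $H$, and a cocycle $\beta$ vanishing on $\{\omega_0\}\times H$, such that all edges have non-negative weight and the following holds. The map $Hg\mapsto\omega_0g$ is injective on the cosets of labels of paths of weight zero that start in $\{x_1,\dots,x_n\}$.
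\end{lemma}

\begin{proof}
Let $T_H$ and $T'_H$ be the convex hulls of $Ho$ and $Ho'$. They have finitely many $H$-orbits of edges. For a finite-index normal subgroup $K<G$, put $\Omega=HK\backslash G$ and $\omega_0=HK$. Let $\beta(\omega_0g,s)$ be the signed number of edges of $[go,gso]$ outside $KT_H$, plus the corresponding number in $T'$. Only the injectivity requires proof.

Choose $L$ so that every path of length $L$ crosses at least $\kappa$ edges in one of the trees. Consider one of the finitely many such paths $\gamma$ starting at some $x_i$, and suppose that the tree is $T$. The stabilisers $A,A'$ of the first and last edges crossed satisfy $A\cap A'=1$ by (T). If $g\gamma$ has weight zero, then
\begin{equation}\label{equation: cosets}
g\in HKfA\cap HKf'A'
\end{equation}
for some $f,f'$ in a finite set independent of $K$.

The set $HfA\cap Hf'A'$ is a finite union of cosets $Hg$. Indeed, if $g=hfa=h'f'a'$, then a centre of the triangle $g,h,h'$ is uniformly close to $gA$, $gA'$ and $H$. Since $A\cap A'=1$, it is uniformly close to $g$.

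Next we claim that, in the profinite completion, $\overline Hf\overline A\cap\overline Hf'\overline{A'}$ is the closure of this set. Suppose that $hfa=f'a'$ there. Given $K$, choose $h_0\in H$, $a_0\in A$ and $a_0'\in A'$ congruent to $h,a,a'$ modulo $\overline K$. Then $1$ lies in the closure of
\[(H\cap K)h_0fa_0(A\cap K)(A'\cap K)(f'a_0')^{-1}.\]
This product is closed in $G$, so it contains $1$. We obtain an element of $HfA\cap f'A'$ congruent to $f'a'$, which proves the claim.

Thus there is a finite set $D\subset G$, containing $1$, such that all these profinite intersections lie in $\overline HD$. Let $S$ consist of $1$ and the edge labels. Choose a finite-index normal subgroup $K_0$ such that distinct cosets in $H\backslash HDS^L$ remain distinct in $HK_0\backslash G$. By compactness, there is $K\subset K_0$ for which all the sets \eqref{equation: cosets} lie in $HK_0D$.

Let $g_0=1,g_1,\dots,g_r$ be the labels of the initial parts of a path as in the statement. For $j\le r-L$ we have $g_j\in HK_0D$. Inductively, $g_j\in HDS\cap HK_0D=HD$ for these $j$. So every $g_j$ lies in $HDS^L$, and the injectivity follows.
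\end{proof}

\subsection{The transfer matrix}
Write $J=J_0+J_1$, where $J_0$ and $J_1$ collect the edges with labels in $B$ and $Bt$, and put $P=(1-J_0)^{-1}J_1$. For $|\zeta|=1$, the trace-preserving automorphism $g\mapsto\zeta^{\psi_1(g)}g$ sends $P$ to $\zeta P$. Therefore
\begin{equation}\label{equation: power}
\ld(1-J)=\ld(1-J_0)+\ld(1-P),\qquad \ld(1-P^k)=k\ld(1-P).
\end{equation}

For a vertex $c$ of $X$, let $u_{y,c}$ be the column obtained by summing over all paths from $X_y$ to $c$. Let $v_{c,z}$ be the row obtained from the paths from $c$ to $X_z$. Their entries lie in $\DD(G)$. Indeed, the paths from $X_y$ to $c$ stay in a bounded neighbourhood of $X_y$. The quotient of this neighbourhood by the stabiliser of $y$ is a finite labelled graph, with matrix $J'$ say, and the entries of $u_{y,c}$ are entries of $(1-J')^{-1}$. The rows are treated in the same way.

For a segment $\sigma=[y,z]$, let $Q_\sigma$ be the sum of the matrices of all $\sigma$-paths, and put $P_\sigma=Q_\sigma(1-J_0)$. By (T), we can choose equivariantly a finite set $F_\sigma$ of vertices over $\sigma$ that meets all $\sigma$-paths. Then $Q_\sigma=\sum_{c\in F_\sigma}u'_cv_{c,z}$, where $u'_c$ sums over the paths from $X_y$ that end at their first visit $c$ to $F_\sigma$. The columns $u'_c$ and $u_{y,c}$ are related by a unitriangular matrix over $\Z G$, so $P_\sigma$ is a matrix over $\DD(G)$. For $k\ge\kappa$, the matrix $P^k$ is the sum of the $P_\sigma$ over the $G$-orbits of segments of length $k$.

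Call $\sigma$ \emph{thin} if the $\sigma$-paths have a common vertex $c$, which we call a \emph{pivot}, or if there are no $\sigma$-paths. In the first case $Q_\sigma=u_{y,c}v_{c,z}$, and we write $u_\sigma,v_\sigma$ for the two factors. A segment containing a thin segment is thin.

\begin{lemma}\label{lemma: transfer}
There are finitely many pairs $(\sigma_a',\sigma_a'')$ of thin segments, each pair carrying paths from the same component of $X/G$, and elements $\xi_a\in\DD(G)$, such that $\Pi=\sum_au_{\sigma_a'}\xi_av_{\sigma_a''}(1-J_0)$ satisfies
\[\ld(1-P^k\Pi)\ge k\ld(1-P)-O(\log k).\]
\end{lemma}

\begin{proof}
Let $\sigma$ be a long segment that is not thin. Apply (T) to its first and last $\kappa$ edges. After translating $\sigma$, every $\sigma$-path contains a path from $F$ to $gF$, and the ends of $\sigma$ are uniformly close to $o$ and $go$. By (M3), $g=a^ihb^j$ with $(a,h,b)$ in a fixed finite list. Let $\Sigma$ be the subtree spanned by $o$ and the axes of those of $a$ and $hbh^{-1}$ that act hyperbolically on $T$. The ends of $a^{-i}\sigma$ are uniformly close to $\Sigma$. So for a fixed $\ell$, removing $\ell$ edges from each end of $\sigma$ leaves a translate of a segment of $\Sigma$.

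Each of the finitely many trees $\Sigma$ is a union of a finite tree and at most two axes. Their segments of length $k-2\ell$ therefore represent a set $\mathcal S_k$ of $O(k)$ orbits, and their segments of length $\kappa$ represent finitely many orbits. Put
\[\Theta_k=P^\ell\Big(\sum_{\sigma\in\mathcal S_k}P_\sigma\Big)P^\ell.\]
Then $P^k-\Theta_k$ is a sum of matrices $P_\sigma$ with $\sigma$ thin.

For $\sigma\in\mathcal S_k$, let $\sigma_1$ and $\sigma_2$ be its first and last $\kappa$ edges. Cut each $\sigma$-path at its first visit to $F_{\sigma_1}$ and its last visit to $F_{\sigma_2}$. The outer parts sum to columns and rows from a fixed finite list. By (M2), the middle part is determined by its endpoints. Hence $\Theta_k=UW_kV$, where $U,V$ are fixed matrices over $\DD(G)$ and $W_k$ is a matrix over $\Z G$ of norm $O(k)$. In any fixed basis of $\DD(G)^n$, the entries of $\Theta_k$ thus have $\|\cdot\|_{\log}=O(\log k)$.

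Let $\UU\subset\DD(G)^n$ be the sum of the images of the $P_\sigma$ with $\sigma$ thin, and let $\NN$ be the intersection of their kernels. The products $PP_\sigma$ and $P_\sigma P$ are sums over the extensions of $\sigma$ by one edge. A row that annihilates $\UU$, or a column in $\NN$, annihilates every term of such a sum. So $\UU$ and $\NN$ are $P$-invariant. Likewise, $P^k-\Theta_k$ has image in $\UU$ and vanishes on $\NN$.

Use a basis adapted to $\UU\cap\NN\subset\UU\subset\DD(G)^n$. Then $P$ is block triangular, and the first and third diagonal blocks of $P^k$ equal those of $\Theta_k$. They contribute at most $O(\log k)$ to $\ld(1-P^k)$. By \eqref{equation: power}, the middle block $P_0$ satisfies
\[\ld(1-P_0^k)\ge k\ld(1-P)-O(\log k).\]
Let $\Pi$ be a projection onto a complement of $\UU\cap\NN$ in $\UU$ that vanishes on $\NN$. Then $\ld(1-P^k\Pi)=\ld(1-P_0^k)$. The columns of $\Pi$ lie in the span of the $u_\sigma$, and its rows lie in the span of the $v_\sigma(1-J_0)$, so $\Pi$ has the stated form. Each $P_\sigma$ with $\sigma$ thin is supported on one component of $X/G$, so $\Pi$ can be chosen separately for each component.
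\end{proof}

\subsection{Handles}
Translate $\sigma_a'$ to start at $o$ and $\sigma_a''$ to end at $o$. We claim that infinitely many rays starting with $\sigma_a'$ are projections of infinite paths. In the relevant component of $X/G$, take cycles $\gamma_1,\gamma_2$ that leave one vertex by different edges, with $\psi_1(\gamma_1)>0$. Extend a $\sigma_a'$-path to a lift of this vertex, follow any word of length $q$ in $\gamma_1\gamma_2$ and $\gamma_2\gamma_1$, and then repeat $\gamma_1$ forever. By (M2), the $2^q$ tails are translates of one another by non-trivial elements of $\ker\psi_1$. Their projections are distinct by (T). This proves the claim, and the same argument applies backwards to $\sigma_a''$.

At most one element of $B$ takes one given segment to another. We can therefore choose the forward rays for different $a$ in distinct $B$-orbits, and likewise the backward rays. For large $r$, the $r$ edges nearest to $o$ already distinguish these orbits. Take $r$ greater than the lengths of all $\sigma_a'$ and $\sigma_a''$.

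By strong connectivity, we obtain a segment $\sigma_a=[o,w_ao]$ that carries a path, begins with the $r$ edges of the forward ray, and ends with the $w_a$-translate of the $r$ edges of the backward ray. Let $\delta_a$ be its $r$-th edge. Every $\sigma_a$-path passes through the pivots of $\sigma_a'$ and $w_a\sigma_a''$. By (M2), all $\sigma_a$-paths agree between the pivots, and so they contain the same edge $e_a$ over $\delta_a$.

Let $D_a^+$ be the half-tree beyond $\delta_a$, and let $D_a^-$ be the $w_a^{-1}$-translate of the half-tree before $\delta_a$. For $k\ge0$, let $S_k$ be the component containing $o$ of the part of $T$ with heights in $[0,k]$. Let $B_k\subset\ker\psi_1$ be its stabiliser, so that $B_0=B$. The half-trees
\[bt^kD_a^+\quad\text{and}\quad bD_a^-\qquad(b\in B_k)\]
miss $S_k$ and are pairwise disjoint. Indeed, if two of them meet, then the geodesic from $S_k$ to a common point begins with the $r$ edges leading towards each of them. These edges determine the sign, the index $a$ and the element $b$.

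Let $T_k$ be the subtree spanned by the vertices outside these half-trees, and let $H_k$ be generated by $B_k$ and the $t^kw_a$. The element $t^kw_a$ maps the vertices outside $D_a^-$ onto those of $t^kD_a^+$. The ping-pong lemma now gives the following.
\begin{itemize}
\item[(H)] The group $H_k$ is the free product of $B_k$ and the free group on the $t^kw_a$, and $hT_k\cap T_k=\varnothing$ for $h\in H_k\setminus B_k$. The edges $t^k\delta_a$ have trivial stabilisers in $H_k$ and lie in distinct $H_k$-orbits, none of which contains an edge of $T_k$.
\end{itemize}

\subsection{The covers}
The group $H=H_0$ equals $B$ or has more than one end, so it is quasiconvex. Apply Lemma~\ref{lemma: face} to it, and let $G_0$ be the stabiliser of $\omega_0$. We call the image of $X_o$ in $X/H$ or $X/G_0$ the \emph{base}. It has $n$ vertices and matrix $J_0$. Let $Y\subset X/H$ be the union of all paths from the base to itself. By the lemma, $Y$ is finite and maps isomorphically onto the union of the paths of weight zero from the base to itself in $X/G_0$.

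Suppose that $[o,ho]$ is directed, with $h\in H$. Then only positive powers of the $w_a$ occur in the normal form of $h$, since a negative power would make the segment cross a translate of $\delta_a$ downwards. So $[o,ho]$ is a concatenation of $H$-translates of the $\sigma_a$. Thus $Y$ consists of the base and the images of the $\sigma_a$-paths.

The cocycle defines an action $(\omega,q)g=(\omega g,q+\beta(\omega,g))$ on $\Omega\times\Z$, in which $B$ fixes $\{\omega_0\}\times\Z$ pointwise. Replace each point $(\omega_0,q)$ in its $t$-orbit by a string of points $(0,q),\dots,(k,q)$, all fixed by $B$. Each HNN relation $ct=tc'$, with $c,c'\in B$, still holds, because $c$ fixes $(\omega_0,q)t^{-1}$ and $c'$ fixes $(\omega_0,q)t$. We obtain a transitive $G$-set with $|\Omega|+k$ points and a cocycle on it. Let $G_k$ be the stabiliser of the point $0$.

The graph $X/G_k$ is obtained from $X/G_0$ by replacing the base with copies numbered $0,\dots,k$. Consecutive copies are joined by the edges of $J_1$. The old edges with labels in $Bt$ now enter copy $0$ and leave copy $k$. Old edges keep their weights, and new edges have weight zero. The same replacement turns $Y$ into a subgraph $Y_k\subset X/G_k$.

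Put $G'=G_k$. Let $X'$ be the preimage of $Y_k$ in $X$, and let $E$ be the preimage of the edges $e_a$ of $Y_k$. Every cycle of weight zero that meets $Y_k$ lies in $Y_k$, by the description of $Y$ above. So \eqref{equation: face}, followed by discarding components, gives (a).

Each vertex of $Y$ outside the base has a lift over $T_0$, unique up to $B$. It lies on a $B$-translate of a $\sigma_a$-path before $e_a$, at positive height, or of a $w_a^{-1}\sigma_a$-path after $w_a^{-1}e_a$, at negative height. Represent the corresponding vertex of $Y_k$ by the $t^k$-translate of this lift in the first case, and by the lift itself in the second. Represent the vertices of copy $j$ by the $t^jx_i$.

With these representatives, every edge other than the $e_a$ lifts over $T_k$ and has label in $B_k$. The edge $e_a$ lifts over a $B_k$-translate of $t^k\delta_a$ and has label in $B_kt^kw_aB_k$. Each component of $X'$ is thus a translate of a subgraph of the $H_k$-orbit of these lifts. By (H), the edges of $E$ are free. A cycle avoiding $E$ has label in $B_k\subset\ker\psi_1$. Finally, $\dens(E)=O(1/k)$, which gives (b) for large $k$.

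\subsection{The determinant}
Let $J_k$ be the matrix of $Y_k$ with the labels inherited from $X/G$. It is conjugate to the matrix just described by a diagonal matrix of group elements. Let $J_k(z)$ be obtained by multiplying the label of each $e_a$ on the left by $z_a$.

First take for the $z_a$ the generators $y_a$ of a new free factor. After the conjugation, the labels of the $e_a$ freely generate a group that forms a free product with $B_k$. This holds for $J_k(y)$ by construction and for $J_k$ by (H). The two matrices therefore correspond under a group isomorphism, and $\ld(1-J_k)=\ld(1-J_k(y))$. Applying Lemma~\ref{lemma: substitution} once for each $a$ gives
\[\ld(1-J_k)\ge\ld(1-J_k(z))-O(1)\]
for any $z_a\in\DD(G)$ independent of $k$.

Now eliminate the vertices outside the $k+1$ copies by a Schur complement. Their block of $1-J_k(z)$ is triangular with respect to the two kinds of vertices above, and $z$ occurs only off the diagonal. So this block is invertible and has $\ld\ge0$. The elimination produces a matrix $R(z)$ leading from copy $k$ to copy $0$. Since the paths through $e_a$ are the $\sigma_a$-paths,
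\[(1-J_0)^{-1}R(z)(1-J_0)^{-1}=\sum_au_{\sigma_a'}\,p_a'z_ap_a''\,v_{\sigma_a''}.\]
Here $p_a',p_a''\in\pm G$ come from the path between the two pivots and do not depend on $k$. Choose $z_a$ with $p_a'z_ap_a''=\xi_a$, so that $(1-J_0)^{-1}R(z)=\Pi$. Eliminating the copies one after another, and using Lemma~\ref{lemma: transfer} and \eqref{equation: power}, we get
\[\ld(1-J_k(z))\ge(k+1)\ld(1-J_0)+\ld(1-P^k\Pi)\ge k\ld(1-J)-O(\log k).\]
As $[G:G_k]=|\Omega|+k$, this proves (c) for large $k$.\qed

\section{Proof of Lemma~\ref{lemma: estimate}}\label{section: estimate}

We first estimate a determinant in which every row carries its own variable.

\begin{lemma}\label{lemma: capacity}
For every $r\times r$ matrix $A$ over $\R G$, there is a finite set $S\subset G\setminus\{1\}$ with the following property. Let $K$ be a normal subgroup of finite index $N$ that misses $S$, and let $\rho$ be the monomial representation induced from a unitary character of $K$. Then
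\[\int_{(S^1)^{rN}}\log\big|\det\big(1-\diag(w)\rho(A)\big)\big|\,dw\ge N\big(\ld(1-A)-2r\big).\]
\end{lemma}

\begin{proof}
Form a graph on $\{1,\dots,r\}$ with an edge $a\to b$ for each non-zero term $A_{ab}(g)g$ of $A_{ab}$. Both sides are additive over diagonal blocks of a block triangular matrix, so we may assume that this graph is strongly connected.

For $s\in\R^r$, put $A_s=\diag(e^s)A\diag(e^{-s})$ and $\Phi(s)=\ld(1+A_s^*A_s)$. We have $\Phi(s)\ge\ld(1+e^{2(s_a-s_b)}A_{ab}^*A_{ab})$, so $\Phi$ is proper modulo constant vectors and attains its minimum. Replacing $A$ by $A_s$ changes neither side of the claim, so assume that the minimum is at $0$. Put $Q=(1+A^*A)^{-1}A^*$. The equation $\Phi'(0)=0$ says that the numbers
\[j(a,b,g)=2A_{ab}(g)\operatorname{Re}\tr(gQ_{ba})\]
form a circulation on the graph: inflow equals outflow at each vertex. Also, $(1-A)^*(1-A)\le2(1+A^*A)$ gives
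\begin{equation}\label{equation: Phi}
\Phi(0)\ge2\ld(1-A)-r\log2.
\end{equation}

Put $M=\rho(A)$ and $d=rN$. For $s\in\R^d$, define
\[\varphi(s)=\log\det(1+M_s^*M_s)=\log\sum_{|I|=|I'|}|\det M_{I,I'}|^2e^{2s(I)-2s(I')},\]
where $s(I)=\sum_{x\in I}s_x$. This function is convex. We show that its infimum is almost as large as $N\Phi(0)$. Below, $C$ denotes constants depending only on $A$.

Fix $\eta>0$. For large $S$, the graph of non-zero entries of $M$ is an $N$-fold cover of the graph of $A$. Approximate $\log(1+x)$ and $(1+x)^{-1}$ uniformly by polynomials on an interval containing the spectrum of $A^*A$ in every unitary representation. Since $\rho(g)$ has zero diagonal for $g\in S$, a sufficiently large $S$ ensures two things. First, $|\varphi(0)-N\Phi(0)|\le\eta N$. Second, in
\[\varphi'(0)s=\sum_{x\to y}2\operatorname{Re}\Big(M_{xy}\big((1+M^*M)^{-1}M^*\big)_{yx}\Big)(s_x-s_y),\]
each coefficient is within $\eta$ of the corresponding $j(a,b,g)$. The lift of a circulation is a circulation, so convexity yields
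\begin{equation}\label{equation: gradient}
\varphi(s)\ge\varphi(0)-\eta V(s),\qquad\text{where }V(s)=\sum_{x\to y}|s_x-s_y|.
\end{equation}

The cover has bounded degree. Colour its edges with at most $C$ colours so that distinct edges $x\to y$ and $x'\to y'$ of one colour satisfy $M_{xy'}=0$. The edges of one colour with $s_x>s_y$ then define a diagonal minor of $M$, whose diagonal entries have modulus at least $1/C$. Keeping only this term of $\varphi$ and summing over the colours, we get
\[\sum_{x\to y}\max(s_x-s_y,0)\le C(\varphi(s)+N).\]
The graph of $A$ carries a strictly positive circulation. Its lift shows that the sum of the negative parts of the $s_x-s_y$ is at most $C$ times the sum of the positive parts. Hence $V(s)\le C(\varphi(s)+N)$. If $\varphi(s)\le\varphi(0)$, it follows that $V(s)\le CN$, and \eqref{equation: gradient} gives
\begin{equation}\label{equation: infimum}
\inf\varphi\ge N(\Phi(0)-C\eta).
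\end{equation}

We now use Gurvits's inequality (\cite{Gur08}). If $p(t)=\det(\sum_{x=1}^dt_xA_x)$, with positive semidefinite $d\times d$ matrices $A_x$ of rank at most $2$, then the coefficient of $t_1\cdots t_d$ in $p$ is at least $2^{-d}\inf_{t>0}p(t)/(t_1\cdots t_d)$. For $p(t)=\det(\diag(t)+M^*\diag(t)M)$, this reads
\[\sum_I|\det M_{I,I}|^2\ge2^{-d}e^{\inf\varphi}.\]
So some $I$ has $\log|\det M_{I,I}|\ge\frac12\inf\varphi-d\log2$.

Up to sign, $\det M_{I,I}$ is a coefficient of $\det(1-\diag(w)M)$. This polynomial has degree at most one in each variable, so by Jensen's formula the integral in the lemma is at least $\log|\det M_{I,I}|$. By \eqref{equation: Phi} and \eqref{equation: infimum}, it is at least $N(\ld(1-A)-\frac32r\log2-C\eta)$. Choose $\eta$ small.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma: estimate}]
Delete the edges that lie on no cycle of $X/G$. Passing to a finite-index subgroup, assume that all the maps to trees which show that the edges of $E$ are free are $G$-equivariant.

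Let $r=|E/G|$, and write $J=J'+UV$, where $J'$ collects the edges outside $E$. Here an edge $e\in E/G$ from $i$ to $j$ with signed label $\pm s$ contributes the entries $U_{ie}=1$ and $V_{ej}=\pm s$. The matrix $J'$ is nilpotent, since $E$ meets all cycles. So $A=V(1-J')^{-1}U$ is an $r\times r$ matrix over $\Z G$ with $\ld(1-A)=\ld(1-J)$. Let $S$ be given by Lemma~\ref{lemma: capacity}.

Let $e$ represent an orbit in $E$, with its map $\pi\colon X\to T$, and put $\delta=\pi(e)$. Let $X_e$ be the component of $X$ containing $e$, and let $H$ and $C$ be the stabilisers of $X_e$ and $\delta$. Since $e$ is free, $H\cap C=1$ and $e$ separates $X_e$. Both pieces are infinite, because $e$ lies on the lift of a cycle. The group $H$ acts freely and cocompactly on $X_e$, so it is finitely generated with more than one end, and hence quasiconvex. If $e'\notin He$ is an edge of $X_e$ with $\pi(e')=g\delta$, then $1\notin HgC$, again because $e$ is free. Only finitely many such double cosets occur.

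By separability and Theorem~\ref{theorem: BRR}, any finite-index subgroup of $G$ contains a finite-index normal subgroup $K$ of $\Gamma$ that misses $S$ and all these double cosets, and satisfies $K\cap HC\subset(K\cap H)(K\cap C)$ for each representative $e$. An edge of $X_e$ over $K\delta$ must then have the form $he$, with $hc\in K$ for some $c\in C$. As $H\cap C=1$, we get $h\in K$. Thus the image of $e$ is the only edge over $K\delta$ in its component of $X/K$. By normality, the same holds for every edge of $E$.

Counting signed crossings of $K\delta$ defines a homomorphism $\alpha_e\colon K\to\Z$. On a cycle in the component of $e$ in $X/K$, it counts the passages through $e$. So in the factor of $Z_K(X)$ belonging to this component, multiplying the label of $e$ by $w_e\in S^1$ has the same effect as multiplying the character by $w_e^{\alpha_e}$.

Haar measure on the character torus is translation invariant. We may therefore introduce independent variables $w_e$ for all $e\in E/K$ without changing the Mahler measure of any factor. Let $\rho_\chi$ be the representation induced from a character $\chi$ of $H_1(K)/\tors$. Summing over the components and using Lemma~\ref{lemma: capacity}, we obtain
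\[\mm(Z_K(X))=\iint\log\big|\det\big(1-\diag(w)\rho_\chi(A)\big)\big|\,dw\,d\chi\ge[G:K]\big(\ld(1-J)-2r\big).\]
Dividing by $\vol(K)$ completes the proof.
\end{proof}

\end{document}
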